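\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,geometry}

\title{On the link invariants associated with configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\src}{\mathcal{S}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ZL}{\check Z^{\mathrm{LMO}}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Configuration space integrals and the Kontsevich integral give two universal invariants of links, which are known to agree up to the anomaly of Bott and Taubes. We prove that this anomaly vanishes in every degree greater than one, so that the two invariants are equal. Using beaded diagrams, we then show that a polynomial invariant of links in a rational homology sphere is determined by its values on links in a ball. It follows that, in every rational homology sphere, the configuration space invariant and the LMO invariant of links agree up to a factor depending only on the manifold.
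\end{abstract}

\maketitle

\section{Introduction}

In \cite{BT}, Bott and Taubes express the terms of perturbative Chern--Simons theory as integrals over configuration spaces. For example, the diagram with one chord between two circles gives the Gauss integral for the linking number. Altschuler and Freidel \cite{AF} and D.~Thurston \cite{Th} assemble these integrals into a universal Vassiliev invariant $Z(S^3,L)$, with values in Jacobi diagrams. Following Kontsevich \cite{K} and Kuperberg and Thurston \cite{KT}, Lescop \cite{L2} extends it to an invariant $Z(M,L)$ of links in rational homology spheres.

There is a second universal invariant, the Kontsevich integral $Z^K(L)$. It can be computed from a link diagram and it contains the quantum invariants \cite{LM}. Its extension to links in $3$-manifolds is the LMO invariant \cite{LMO,BGRT}, which is defined by surgery.

Whether $Z(S^3,L)=Z^K(L)$ is a long-standing question (see \cite[Section 3]{Oh}). The obstruction is the \textit{anomaly} $\alpha=\sum_{n\geq1}\alpha_n$, a series of Jacobi diagrams on a line which accounts for the configurations collapsing to a point of the link. Poirier \cite{Po2} shows that the two invariants coincide if $\alpha=\alpha_1$, and Lescop \cite{L1} shows that, in general, they differ by an explicit function of $\alpha$. The terms of even degree vanish by symmetry, and Poirier obtains $\alpha_3=0$ and, with a computer, $\alpha_5=0$. A second anomaly $\beta=\sum_{n\geq1}\beta_n$ governs the dependence on a parallelization of $M$. It also vanishes in even degree, and $\beta_3=0$ by Corbineau \cite{Co}. To our knowledge, $\alpha_n$ was unknown for every odd $n\geq7$.

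The purpose of this paper is to compare the two constructions, first in $S^3$ and then in all rational homology spheres. We begin with the anomalies.

\begin{THM}[Theorem \ref{thm-anomaly}]\label{A}
For $n\geq2$, we have $\alpha_n=0$ and $\beta_n=0$.
\end{THM}

\begin{COR}[Corollary \ref{cor-S3}]\label{B}
For every link $L$ in $S^3$, we have $Z(S^3,L)=Z^K(L)$.
\end{COR}

To leave $S^3$, we use an idea from the work of Katada \cite{Ka} and Vespa \cite{V} on the category of Jacobi diagrams in handlebodies of Habiro and Massuyeau \cite{HM}. In \cite{V}, the edges of the diagrams carry beads in a free group. Arbitrary beads on the underlying $1$-manifold give functors which are not polynomial. Without them one gets polynomial functors of degree $2n$, because a diagram of degree $n$ has at most $2n$ legs.

We apply this count of legs to the integrals themselves, with beads in $\pi_1(M)$. It shows that the degree $n$ part of $Z(M,L)$ is \textit{polynomial} of degree at most $2n$ in $L$, in the sense of Section \ref{sec-poly}. A polynomial invariant sees a bead only through the quotient of the group algebra by a power of the augmentation ideal. For a rational homology sphere this quotient is the ground field, so the beads can be erased.

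\begin{THM}[Theorem \ref{thm-rigid}]\label{C}
Let $M$ be a connected oriented $3$-manifold. The polynomial invariants of links in $M$ are determined by their values on links contained in a ball iff $H_1(M;\Q)=0$.
\end{THM}

Let $\ZL(M,L)$ be the LMO invariant of the pair $(M,L)$ divided by that of $M$ (see Section \ref{sec-LMO} for the normalization). Combining the previous results, we obtain:

\begin{THM}[Theorem \ref{thm-main}]\label{D}
For every link $L$ in a rational homology sphere $M$, we have
$$Z(M,L)=Z(M,\emptyset)\,\ZL(M,L).$$
\end{THM}

We do not prove that the remaining factor $Z(M,\emptyset)$ is the LMO invariant of $M$. The closest earlier comparison outside $S^3$ that we know concerns this factor: by Moussard \cite{Mo}, the two invariants distinguish the same rational homology spheres with a given order of $H_1$.

\medskip
Theorem \ref{A} needs an ingredient of another kind. We replace the round form on the sphere of directions by a Gaussian form of Mathai and Quillen \cite{MQ}, \textit{centred on the direction of the line}. The coordinates transverse to the line can then be integrated exactly, and the contribution of each diagram is zero. The identity behind this (Proposition \ref{prop-gauss}) is an equivariant version of the vanishing of the square of the Pfaffian form of a graph, due to Balduf and Gaiotto \cite{BG} and to Brown, Hu and Panzer \cite{BHP}; see \cite{BH} for the comparison of their forms. Khoroshkin and Willwacher \cite{KW} compute equivariant integrals of graphs without legs by localization. Their result is closely related to our statement on $\beta$, which is not needed for Corollary \ref{B} or Theorem \ref{D}.

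The notion of polynomial invariant is that of Goussarov \cite{Go}, and its affinity with configuration space integrals is noted in \cite{BN}.

\tableofcontents

\noindent\textbf{Notation.}
\begin{itemize}
\item Vector spaces are real, unless otherwise stated.
\item A Jacobi diagram $\Gamma$ has a set of vertices $V(\Gamma)$ and a set of edges $E(\Gamma)$. Its univalent vertices are called \textit{legs}, and its degree is $|V(\Gamma)|/2$. Components without legs are allowed.
\item $\Gamma$ is \textit{connected} if the uni-trivalent graph is connected, without the help of the $1$-manifold. Sums over diagrams exclude those with a looped edge.
\item $\A(X)$ is the degree completion of the space of Jacobi diagrams on the oriented $1$-manifold $X$, modulo the AS, IHX and STU relations.
\item $\theta$ is the diagram with one chord on a line, and $\#_j$ denotes insertion on the $j$-th component.
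\item A link is a smooth embedding $L=(K_j)_j$ of a finite union $\src$ of numbered oriented circles. Links are unframed, unless otherwise stated.
\end{itemize}

\section{Configuration space invariants}

\subsection{The anomalies}\label{def-anomaly}
Let $\xi$ be an oriented Euclidean vector bundle of rank $3$ over a manifold $X$, with unit sphere bundle $S(\xi)$. A $2$-form $\omega$ on $S(\xi)$ is \textit{admissible} if it is closed, has integral $1$ on each fibre, and is sent to $-\omega$ by the fibrewise antipodal map. We consider two situations.
\begin{itemize}
\item In the \textit{closed case}, $\Gamma$ is a connected trivalent diagram. For $x\in X$, let $Q_x(\Gamma)$ be the space of injections $V(\Gamma)\to\xi_x$, modulo translations and positive dilations. Its dimension is $2|E(\Gamma)|-4$.
\item In the \textit{pointed case}, $\xi$ has a unit section $v$, and $\Gamma$ is a connected diagram on $\R$ with at least one leg. Let $Q_x(\Gamma)$ be the space of injections $V(\Gamma)\to\xi_x$ sending the legs to the line $\R v_x$ in their given order, modulo translations along this line and positive dilations. Its dimension is $2|E(\Gamma)|-2$.
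\end{itemize}
These spaces form a bundle $q:Q(\Gamma)\to X$. After orienting the edges, the direction of an edge $e$ gives a map $p_e:Q(\Gamma)\to S(\xi)$. The fibres of $q$ are oriented by the usual rule, and they have a compactification with corners to which the maps $p_e$ extend smoothly \cite{BT,Po1,L2}. Set
\begin{equation}\label{eq-an}
a_n(\omega)=\sum_{\deg\Gamma=n}\frac{1}{|\Aut\Gamma|}\;q_*\Big(\bigwedge_{e\in E(\Gamma)}p_e^*\omega\Big)\,[\Gamma],
\end{equation}
where $q_*$ is integration along the fibres. In the pointed case, this is a $2$-form on $X$ with values in $\A(\R)$. In the closed case, it is a $4$-form with values in $\A(\emptyset)$.

The anomalies are defined as follows (see \cite{Po1} and \cite[Chapter 10]{L2}). For the first, take the pointed case with $X=S^2$, $\xi=S^2\times\R^3$, $v_x=x$ and the round form $\omega$ of volume $1$. Then
$$\alpha_n=\frac12\int_{S^2}a_n(\omega).$$
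The second anomaly $\beta_n$ is the integral of $a_n(\omega)$, in the closed case, for a bundle over $S^4$ generating $\pi_3(SO(3))$.

\subsection{The invariant of links}
Let $M$ be an oriented rational homology sphere and $\check M=M\setminus\{\infty\}$. Fix a parallelization $\tau$ of $\check M$ which is standard near $\infty$, and an antisymmetric homogeneous propagating form $\omega_M$ \cite{L2}. This is a closed $2$-form on the compactified space of pairs of distinct points of $\check M$. All that matters below is that it is chosen independently of the link.

For $L:\src\to\check M$ a link and $\Gamma$ a diagram on $\src$, let $I(L,\Gamma)$ be the integral of $\bigwedge_ep_e^*\omega_M$ over the configurations of $V(\Gamma)$ in $\check M$ whose legs lie on $L$ in their given cyclic orders. Here $p_e$ records the two ends of $e$. This integral is absolutely convergent. Let $I_\theta(K_j)$ be the integral of $\omega_M$ over the pairs of distinct points of $K_j$, and set
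\begin{equation}\label{eq-Z}
Z(M,L)=\exp\Big(-\frac{p_1(\tau)}4\beta\Big)\prod_j\Big(\exp\big(-I_\theta(K_j)\,\alpha\big)\#_j\Big)\sum_\Gamma\frac{I(L,\Gamma)}{|\Aut\Gamma|}[\Gamma]\ \in\A(\src),
\end{equation}
where $p_1(\tau)$ is the Pontryagin number of $\tau$.

We denote by $Z^K(L)$ the Kontsevich integral of $L\subset S^3$ with the zero framing, in the functorial normalization of Le and Murakami \cite{LM}. Its value on the unknot is denoted by $\nu$. We will use the following known results.

\begin{thm}\label{thm-known}
\begin{enumerate}
\item \cite[Chapters 7 and 10]{L2} $Z(M,L)$ depends only on the oriented diffeomorphism type of $(M,L)$.
\item \cite[Chapter 10]{L2} If $L$ is contained in a ball, then $Z(M,L)=Z(M,\emptyset)\,Z(S^3,L)$.
\item \cite{Po2,L1} If $\alpha_n=0$ for all $n\geq2$, then $Z(S^3,L)=Z^K(L)$ for every link $L$.
\end{enumerate}
\end{thm}

\section{On Gaussian forms}\label{sec-gauss}

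This section involves no diagrams. It contains the computation on which Theorem \ref{thm-anomaly} rests.

\subsection{An admissible form}
Let $T\to X$ be a Hermitian line bundle with a unitary connection. In a local unitary frame, write $c$ for the fibre coordinate, $\nabla c=dc+iac$ with $a$ a real $1$-form, and $F=da$. The Mathai--Quillen form on $T$ is
\begin{equation}\label{eq-U}
U(c)=\frac1{2\pi}e^{-|c|^2}\big(i\,\nabla c\wedge\nabla\bar c-F\big).
\end{equation}
For $c=\rho e^{i\varphi}\neq0$, we have $U=-\frac1{2\pi}d\big(e^{-\rho^2}(d\varphi+a)\big)$. So $U$ is closed and has integral $1$ on each fibre.

Let $\xi=T\oplus\R$. We write a vector of $\xi$ as $(z,h)$, and call $h$ its \textit{height} and $z/h$ its \textit{slope}. Away from the equator $h=0$, define a form on $S(\xi)$ by
\begin{equation}\label{eq-omegaG}
\omega^G=\tfrac12\sgn(h)\,U(z/h).
\end{equation}

\begin{lem}\label{lem-adm}
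The form $\omega^G$ extends smoothly to an admissible form on $S(\xi)$.
\end{lem}

\begin{proof}
Near the equator, $\omega^G=-\frac1{4\pi}d\big(f\,(d\arg z+a)\big)$ with $f=\sgn(h)e^{-|z|^2/h^2}$. The function $f$ is smooth there, so $\omega^G$ is smooth and closed. The antipodal map preserves the slope and changes the sign of $h$, so it sends $\omega^G$ to $-\omega^G$. It also reverses the orientation of the fibres, so each hemisphere contributes $1/2$ to the integral.
\end{proof}

\subsection{Integration along a moving subspace}
Let $E$ be a finite set and $W_0\subset\R^E$ a subspace of codimension $r$. Let $B$ be a manifold, and $D$ a smooth map from $B$ to the invertible \textit{diagonal} real $E\times E$ matrices. For $b\in B$, set $W_b=D(b)^{-1}W_0$. Let $\mathcal W\to B\times X$ be the complex vector bundle with fibre $W_b\otimes_\R T_x\subset(T_x)^E$, and write its points as $c=(c_e)_{e\in E}$.

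\begin{prop}\label{prop-gauss}
The integral of $\bigwedge_{e\in E}U(c_e)$ along the fibres of $\mathcal W$ is $(-F/2\pi)^r$. In particular, it is the pull-back of a form on $X$.
\end{prop}

\begin{proof}
The statement is local. Choose a unitary frame of $T$, and real matrices $g_W$ and $g_N$, depending on $b$, whose columns are orthonormal bases of $W_b$ and $W_b^\perp$. Let $\Phi=D^{-1}dD$, a diagonal matrix of $1$-forms, and set
$$Y=g_N^{\top}\Phi\,g_W,\qquad S=g_N^{\top}\Phi\,g_N.$$
We have $g_W=D^{-1}g_0K$, with $g_0$ a constant basis of $W_0$ and $K$ invertible. Hence $dg_W=-\Phi g_W+g_WK^{-1}dK$, and $g_N^\top dg_W=-Y$.

\textit{Change of frame.} The $2$-forms $\phi_e=i\nabla c_e\wedge\nabla\bar c_e$ commute and have square zero. Therefore
$$\bigwedge_e(\phi_e-F)=\sum_k\frac1{k!}\Big(\sum_e\phi_e\Big)^k(-F)^{|E|-k}.$$
The right hand side does not change if the column $\nabla c$ is multiplied by a real orthogonal matrix. Write $c=g_Wy$ with $y\in\C^{|E|-r}$. Then
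$$g_W^\top\nabla c=\nabla y+(g_W^\top dg_W)y=:\eta,\qquad g_N^\top\nabla c=-Yy,$$
so that
$$\bigwedge_eU(c_e)=\frac{e^{-|y|^2}}{(2\pi)^{|E|}}\bigwedge_{j=1}^{|E|-r}\big(i\,\eta_j\wedge\bar\eta_j-F\big)\wedge\bigwedge_{k=1}^r\big(i\,(Yy)_k\wedge(Y\bar y)_k-F\big).$$

\textit{Gaussian integration.} The last product contains no $dy_j$ or $d\bar y_j$, and $\eta_j-dy_j$ contains none either. So only the term $\bigwedge_ji\,dy_j\wedge d\bar y_j$ of the first product contributes to the integral. The integral is thus $(2\pi)^{-r}$ times the expectation of the last product, for independent standard complex Gaussian variables $y_j$.

Let $R$ be the $r\times r$ matrix of $2$-forms $R_{kl}=\sum_jY_{kj}\wedge Y_{lj}$. Wick's formula reads
$$\mathbb E\big[y_{j_1}\bar y_{l_1}\cdots y_{j_m}\bar y_{l_m}\big]=\sum_{\sigma\in\mathfrak S_m}\prod_u\delta_{j_u,l_{\sigma(u)}}.$$
The entries of $Y$ anticommute, so for $J\subset\{1,\ldots,r\}$ we get
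$$\mathbb E\Big[\bigwedge_{k\in J}(Yy)_k\wedge(Y\bar y)_k\Big]=\det\,(R_{kl})_{k,l\in J}.$$
The integral is therefore
\begin{equation}\label{eq-det}
(2\pi)^{-r}\sum_{m=0}^ri^m\,e_m(R)\,(-F)^{r-m},
\end{equation}
where $e_m(R)$ is the sum of the principal $m\times m$ minors of $R$.

\textit{Vanishing.} Since $\Phi$ is diagonal, it is symmetric and $\Phi\wedge\Phi=0$. Using $g_Wg_W^\top+g_Ng_N^\top=1$, we obtain
$$0=g_N^\top(\Phi\wedge\Phi)g_N=R+S\wedge S.$$
Hence $\tr R^m=(-1)^m\tr S^{2m}$. The entries of $S$ are $1$-forms, so a cyclic permutation of the factors gives $\tr S^{2m}=-\tr S^{2m}$ for $m\geq1$. All the traces $\tr R^m$ vanish. By Newton's identities in the commutative algebra of even forms, $e_m(R)=0$ for $m\geq1$. Only the term $m=0$ of (\ref{eq-det}) remains.
\end{proof}

\begin{rem}
Up to sign, $R$ is the curvature of the bundle $W_b^\perp=D(b)W_0^\perp$. This bundle has a flat structure which does not preserve the metric, and the last step is the classical vanishing of the Pontryagin forms in this situation. For $F=0$ and $W_0$ the space of coboundaries of a graph, the proposition is the vanishing result of \cite{BG,BHP}.
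\end{rem}

\section{The anomalies}

\begin{thm}\label{thm-anomaly}
For $n\geq2$, we have $\alpha_n=0$ and $\beta_n=0$.
\end{thm}

We deduce this from two propositions. The first allows us to change the admissible form, and the second treats the Gaussian form.

\subsection{Changing the form}
It is known that $\alpha_n$ can be computed with any form of volume $1$ on $S^2$. We need forms which also depend on the direction of the line. The usual argument \cite{K,BT,Po1,L2} covers this, and we go through it to show that only admissibility is used.

\begin{prop}\label{prop-change}
In both cases of Section \ref{def-anomaly}, the form $a_n(\omega)$ is closed, and its cohomology class does not depend on the admissible form $\omega$.
\end{prop}

\begin{proof}
By the fibrewise Stokes formula, $da_n(\omega)$ is the sum of the integrals along the codimension one faces of the compactified fibres. Such a face corresponds to the collapse of a proper subset $P\subset V(\Gamma)$, with $|P|\geq2$, whose legs are consecutive. A point of this face consists of a configuration of $\Gamma/P$ and of an infinitesimal configuration of $P$, modulo translations and dilations. Let $\Gamma_P$ be the subgraph spanned by $P$. The directions of the edges of $\Gamma_P$ depend only on the second configuration, and those of the other edges depend only on the first.

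A face contributes zero if, locally, it carries a non-zero vector field tangent to the fibres which preserves all the maps $p_e$. We consider the following cases.
\begin{enumerate}
\item $\Gamma_P$ is disconnected and $|P|\geq3$. Translate one component of $\Gamma_P$, along $v$ in the pointed case. This is not a combination of a global translation and a dilation, because the component or its complement has at least two points. The contribution is zero.
\item $|P|=2$, $\Gamma_P$ has no edge, and $P$ contains a trivalent vertex. The infinitesimal configuration ranges over a sphere on which no $p_e$ depends. The contribution is zero.
\item $|P|\geq3$, and a trivalent vertex of $\Gamma$ has valence $1$ in $\Gamma_P$. Slide this vertex along its edge in $\Gamma_P$. The contribution is zero.
\item A trivalent vertex $u$ of $\Gamma$ has valence $2$ in $\Gamma_P$, with neighbours $u'$ and $u''$, possibly equal. Kontsevich's involution replaces the position $x_u$ by $x_{u'}+x_{u''}-x_u$. It is defined almost everywhere and reverses the orientation of the fibres. It exchanges the directions of the two edges and changes both signs, so it preserves the product of the two forms $p_e^*\omega$. The contribution is zero.
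\end{enumerate}
If $\Gamma_P$ is connected and all the trivalent vertices in $P$ have valence $3$ in $\Gamma_P$, then $P=V(\Gamma)$, since $\Gamma$ is connected. This is excluded. So the only other faces are the principal ones: $P$ consists of two consecutive legs, or of two vertices, at least one of them trivalent, joined by exactly one edge.

For the second type, integration over the direction of this edge gives the factor $1$. In both types we are left with an integral over the configurations of $\Gamma/P$. The terms with the same contracted diagram add up to a multiple of an IHX or an STU relation. This is the usual verification of signs and symmetry factors \cite{Po1,L2}, which does not involve $\omega$.

One point needs care, since (\ref{eq-an}) contains only connected diagrams. In an STU relation, the diagram with the extra trivalent vertex may be connected while the other two are not. The contracted diagram then consists of two pieces meeting at a single point of the line. Dilating one piece about this point preserves all the directions, so this face contributes zero by itself. We conclude that $da_n(\omega)=0$.

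Now let $\omega_0$ and $\omega_1$ be admissible. Their difference has integral zero on the fibres, so by the Gysin sequence its class comes from $X$. This class is both invariant and anti-invariant under the antipodal map, hence it is zero. By averaging, $\omega_1-\omega_0=d\lambda$ with $\lambda$ anti-invariant. The form $\omega_0+d(s\lambda)$ is admissible over $X\times[0,1]$, where $s$ is the coordinate on the interval. By the first part, it gives a closed form on $X\times[0,1]$ which restricts to $a_n(\omega_0)$ and $a_n(\omega_1)$ at the two ends.
\end{proof}

\subsection{The Gaussian integrals}
Suppose that $\xi=T\oplus\R v$. In the pointed case, this always holds, with $T=v^\perp$. Choose a unitary connection on $T$, and let $\omega^G$ be the form (\ref{eq-omegaG}).

\begin{prop}\label{prop-zero}
In both cases, for every connected diagram $\Gamma$ of degree $n\geq2$, we have
$$q_*\Big(\bigwedge_{e\in E(\Gamma)}p_e^*\omega^G\Big)=0.$$
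\end{prop}

\begin{proof}
Write $V=V(\Gamma)$ and $E=E(\Gamma)$. The integrand extends to the compactified fibres, so it is absolutely integrable. We may therefore discard the configurations in which two vertices have the same height, and apply Fubini's theorem.

Use vertical translations and dilations to normalize the heights $h:V\to\R$ by $\sum_uh(u)=0$ and $\sum_uh(u)^2=1$. They then range over an open subset $B$ of a sphere of dimension $2n-2$, with finitely many components. The order of the legs only determines which components occur.

Let $\mathcal Z$ be the space of functions $V\to\R$ which vanish on the legs, in the pointed case, or at one chosen vertex, in the closed case. The horizontal positions of the vertices form an element $z\in\mathcal Z\otimes T_x$. Thus, up to a set of measure zero, $Q(\Gamma)$ is the total space of the bundle $\mathcal Z\otimes T$ over $B\times X$.

For $e$ an edge from $u$ to $u'$ and $f:V\to\R$, set $(\delta f)_e=f(u')-f(u)$. Since $\Gamma$ is connected, $\delta$ is injective on $\mathcal Z$. Let $W_0=\delta\mathcal Z\subset\R^E$, and let $D(h)$ be the diagonal matrix with entries $(\delta h)_e$. The slopes of the edges are the coordinates of
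$$c=D(h)^{-1}\delta z.$$
So $z\mapsto c$ identifies our bundle with the bundle $\mathcal W$ of Proposition \ref{prop-gauss}. On each component of $B$ the signs of the $(\delta h)_e$ are constant, and
$$\bigwedge_ep_e^*\omega^G=\pm2^{-|E|}\bigwedge_eU(c_e).$$
By Proposition \ref{prop-gauss}, the integral over $z$ is $\pm2^{-|E|}(-F/2\pi)^r$, where $r$ is the codimension of $W_0$. This form is pulled back from $X$. Since $\dim B=2n-2>0$, its integral along $B$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-anomaly}]
Let $n\geq2$. By Lemma \ref{lem-adm} and Proposition \ref{prop-change}, we can compute $\alpha_n$ with the form $\omega^G$ associated with the splitting $\R^3=v^\perp\oplus\R v$ over $S^2$. By Proposition \ref{prop-zero}, $\alpha_n=0$.

In the closed case, Proposition \ref{prop-change} shows that $[a_n(\omega)]$ depends only on $\xi$, and this class is natural under pull-backs. It is therefore a characteristic class. Since $H^4(BSO(3);\R)$ is spanned by $p_1$, it equals $p_1(\xi)\otimes\gamma_n$ for some $\gamma_n\in\A(\emptyset)$ independent of $\xi$. Take $\xi=T\oplus\R$ with $T$ the tautological line bundle over $\C P^2$, for which $p_1(\xi)=c_1(T)^2\neq0$. Proposition \ref{prop-zero} gives $\gamma_n=0$, hence $\beta_n=0$.
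\end{proof}

\begin{rem}
For $n=1$, the space $B$ is finite and the same computation returns the known values, up to the orientation conventions. For the chord, $r=1$ and $B$ is a point. The integral is half of the Euler number of $S^2$, which gives $\alpha_1=\theta/2$. For the theta graph $\Theta$, we have $r=2$, $|B|=2$ and $|\Aut\Theta|=12$. This gives $\gamma_1=\pm\Theta/48$, in agreement with $\beta_1=\Theta/12$.
\end{rem}

By Theorem \ref{thm-known} (3), we deduce:

\begin{cor}\label{cor-S3}
For every link $L$ in $S^3$, we have $Z(S^3,L)=Z^K(L)$.
\end{cor}

\section{Polynomial invariants and beaded diagrams}\label{sec-poly}

\subsection{Generalities on polynomial invariants}
Let $M$ be a connected oriented $3$-manifold. A \textit{system of $m$ detours} consists of disjoint closed intervals $J_1,\ldots,J_m\subset\src$ and of links $L_P:\src\to M$, for $P\subset\{1,\ldots,m\}$, such that:
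\begin{itemize}
\item outside the intervals $J_i$, the map $L_P$ does not depend on $P$;
\item on $J_i$, it depends only on whether $i\in P$.
\end{itemize}
Let $f$ be a function on embeddings $\src\to M$, with values in a vector space. We say that $f$ is \textit{polynomial of degree at most $d$} if
$$\sum_P(-1)^{|P|}f(L_P)=0$$
for every system of more than $d$ detours. This sum plays the role of a cross-effect. For isotopy invariants, this is the notion of finite degree of \cite{Go}.

Equivalently, on each system of detours, $f(L_P)$ is a polynomial of degree at most $d$ in the indicator variables of $P$. Hence a bilinear expression in functions of degrees at most $d$ and $d'$ has degree at most $d+d'$.

The next proposition is the counterpart, for integrals, of the polynomiality theorems of \cite{Ka,V}.

\begin{prop}\label{prop-Zpoly}
For $M$ a rational homology sphere, the degree $n$ part of $Z(M,-)$ is polynomial of degree at most $2n$.
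\end{prop}

\begin{proof}
By general position, we can assume that a given system of detours avoids $\infty$. Let $\Gamma$ be a diagram with $s$ legs and $t$ trivalent vertices. Up to sets of measure zero, all the integrals $I(L_P,\Gamma)$ are taken over the same open subset of $\src^s\times\check M^t$.

Suppose that there are more than $s$ detours. At each point of the domain, some interval $J_i$ contains no leg, so the integrand does not depend on whether $i\in P$. The alternating sum of the integrands vanishes pointwise. Thus $I(-,\Gamma)$ has degree at most $s\leq2\deg\Gamma$. In the same way, $I_\theta(K_j)$ has degree at most $2$. The result follows from (\ref{eq-Z}).
\end{proof}

\subsection{Erasing the beads}

\begin{thm}\label{thm-rigid}
Let $M$ be a connected oriented $3$-manifold. The following conditions are equivalent:
\begin{enumerate}
\item $H_1(M;\Q)=0$;
\item every polynomial isotopy invariant of links in $M$ which vanishes on the links contained in a ball is zero.
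\end{enumerate}
\end{thm}

Let $f$ be a polynomial isotopy invariant of degree at most $d$, and let $\pi=\pi_1(M)$. We extend $f$ to singular links by the Vassiliev skein relation. The resolutions of $k$ double points form a system of $k$ detours, so $f$ vanishes on singular links with more than $d$ double points.

Fix a chord diagram $C$ on $\src$ with $k$ chords. Let $G_C$ be the graph obtained from $\src$ by identifying the two ends of each chord, with one extra vertex on each circle that meets no chord. Choose a maximal forest in $G_C$, and let $e_1,\ldots,e_r$ be the other edges. An element $(g_1,\ldots,g_r)\in\pi^r$ defines a \textit{beaded diagram}, with the bead $g_i$ on $e_i$. It determines a homotopy class of maps $G_C\to M$, sending the forest to the base point and $e_i$ to a loop representing $g_i$. Every homotopy class arises in this way, and contains singular links of type $C$.

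\begin{lem}\label{lem-beads}
Suppose that $f$ vanishes on singular links with $k+1$ double points.
\begin{enumerate}
\item On singular links of type $C$, the invariant $f$ is given by a function $f_C$ on $\pi^r$.
\item In each variable, the linear extension of $f_C$ to $\R[\pi]$ vanishes on $I^{d+1}$, where $I$ is the augmentation ideal.
\end{enumerate}
\end{lem}

\begin{proof}
Two singular links of type $C$ which are homotopic as maps from $G_C$ are joined by a path of smooth maps $\src\to M$ identifying the ends of each chord. Cusps, tangencies at the double points and triple points have codimension at least $2$. So a generic path consists of isotopies and of finitely many crossing changes. The crossing changes do not alter $f$, by hypothesis. This proves (1).

For (2), fix all the beads except the one on an edge $e_i$, and let $\psi$ be the resulting function on $\pi$. Let $u_1,\ldots,u_{d+1}\in\pi$. Represent the bead $1$ by an arc passing $d+1$ times near the base point. At the $j$-th passage, allow a detour along a loop representing $u_j$. By general position, all the resulting maps are singular links of type $C$, with the same double points.

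For each resolution of the double points, we get a system of $d+1$ detours. The choice $P$ gives the bead $\prod_{j\in P}u_j$, in increasing order. Since $f$ has degree at most $d$,
$$\psi\big((u_1-1)\cdots(u_{d+1}-1)\big)=0.$$
These products span $I^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Suppose that $H_1(M;\Q)=0$. Then $I/I^2\simeq H_1(M;\R)=0$, so that $I^{d+1}=I$. Let $f$ be as above, and suppose that it vanishes on links contained in a ball. We show by descending induction on $k$ that $f$ vanishes on singular links with $k$ double points.

This holds for $k>d$. If it holds for $k+1$, then by Lemma \ref{lem-beads} each function $f_C$ vanishes on $I$ in each variable, so it is constant. Its value at $(1,\ldots,1)$ is the value of $f$ on a singular link contained in a ball, which is zero. The case $k=0$ gives $f=0$.

Conversely, suppose that $H_1(M;\Q)\neq0$. Evaluating a non-zero class of $H^1(M;\R)$ on a knot gives a non-zero invariant of degree $1$, which vanishes on knots in a ball.
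\end{proof}

\begin{rem}
The theorem is false if polynomial invariants are replaced by Vassiliev invariants. For $\pi\neq1$, the function equal to $0$ on null-homotopic knots and to $1$ on the others has Vassiliev order $0$. This parallels the difference, in \cite{V}, between the functors $\mathbf A_d(n,-)$, which are not polynomial for $n\geq1$, and their polynomial subfunctors $\mathbf A_d(n,-)_{\mathbf 0}$.
\end{rem}

\section{Comparison with the LMO invariant}

\subsection{Definition}\label{sec-LMO}
We use the form of the LMO invariant given by the {\AA}rhus integral \cite{BGRT}. Present the rational homology sphere $M$ by surgery on a framed link $A\subset S^3$. Its linking matrix $\Lambda$ is invertible. Let $L$ be a link in $S^3\setminus A$, with the zero framing in $S^3$.

Take the Kontsevich integral of $A\cup L$, with each component of $A$ cut open at one point. Insert $\nu$ on each component of $A$, and apply the inverse of the symmetrization map to these components. The result is a series of diagrams having legs on $L$ and free legs coloured by the components of $A$. It has the form
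$$\exp\Big(\frac12\sum_{i,j}\Lambda_{ij}\,s_{ij}\Big)\sqcup R(A,L),$$
where $s_{ij}$ is the strut with colours $i$ and $j$, and no diagram of $R(A,L)$ contains such a strut. Let $\langle R(A,L)\rangle\in\A(\src)$ be the sum over all the ways of gluing the coloured legs in pairs, with weight $-(\Lambda^{-1})_{ij}$ for a pair of colours $i,j$.

By \cite{LMO,BGRT}, the quotient $\langle R(A,L)\rangle/\langle R(A,\emptyset)\rangle$ is an invariant of the framed link $L$ in $M$. Raising the framing of $K_j$ by one inserts $\exp(\theta/2)$ on $K_j$. If $\ell_j$ is the vector of linking numbers of $K_j$ with the components of $A$, then the self-linking number of $K_j$ in $M$ is $w_j=-\ell_j^\top\Lambda^{-1}\ell_j$. So
\begin{equation}\label{eq-LMO}
\ZL(M,L)=\prod_j\Big(\exp(-w_j\theta/2)\#_j\Big)\frac{\langle R(A,L)\rangle}{\langle R(A,\emptyset)\rangle}
\end{equation}
is an invariant of the unframed link $L$ in $M$.

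If $L$ lies in a ball disjoint from $A$, then $\ell_j=0$ and $R(A,L)=R(A,\emptyset)\sqcup Z^K(L)$. Hence, for a link contained in a ball,
\begin{equation}\label{eq-local}
\ZL(M,L)=Z^K(L).
\end{equation}

\subsection{Polynomiality of the LMO invariant}
In this section, a \textit{double point} is a transverse intersection of two strands of $L$, or of a strand of $L$ with a strand of the fixed link $A$. The following argument is due to Goussarov \cite{Go} (see also \cite{BN}).

\begin{lem}\label{lem-Gou}
Let $f$ be an isotopy invariant of links in $S^3\setminus A$ whose alternating sum over the resolutions of $k+1$ double points always vanishes. Then $f$ is polynomial of degree at most $2k+1$.
\end{lem}

\begin{proof}
Consider a singular link with $j$ double points and $m$ detours away from the double points. We show, by descending induction on $j$, that the alternating sum of $f$ over all the resolutions and all the detours vanishes when $m\geq2(k+1-j)$. For $j\geq k+1$, this is the hypothesis.

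Let $j\leq k$, so that $m\geq2$. Since $S^3$ is simply connected, we can deform one of the two arcs of the first detour to the other, keeping its ends fixed. At the end of the deformation the alternating sum is zero.

During a generic deformation, the moving arc crosses, finitely many times, itself, $A$, the fixed part of the link, or an arc of another detour. At each such moment, the sum jumps by a combination of alternating sums with $j+1$ double points. In these sums, only the first detour and at most one other have been frozen. At least $m-2\geq2(k+1-(j+1))$ detours remain, so the jumps vanish by induction.

The case $j=0$ is the statement.
\end{proof}

\begin{prop}\label{prop-LMOpoly}
The degree $n$ part of $\ZL(M,-)$ is a polynomial invariant of links in $M$.
\end{prop}

\begin{proof}
By general position, a system of detours in $M$ can be moved off the surgery solid tori. So it suffices to bound the degree for links in $S^3\setminus A$.

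Consider a diagram of $R(A,L)$ with $u$ coloured legs, $s$ legs on $L$ and $t$ trivalent vertices. Gluing its coloured legs gives diagrams of degree $n=(s+t)/2$. Each coloured leg is adjacent to a trivalent vertex or to a leg on $L$, so $u\leq s+3t\leq6n$. The original diagram therefore has degree at most $4n$.

Now resolve $k$ double points, using the same cut points on $A$ for all the resolutions. The alternating sum of the Kontsevich integrals starts in degree at least $k$. The matrix $\Lambda$ is the same for all the resolutions, so the alternating sum of the series $R(A,L)$ also starts in degree at least $k$. For $k>4n$, it contributes nothing to the degree $n$ part of $\langle R(A,L)\rangle$. By Lemma \ref{lem-Gou}, this degree $n$ part is polynomial.

Finally, the entries of $\ell_j$ have degree at most $1$, so $w_j$ has degree at most $2$, and the denominator in (\ref{eq-LMO}) is constant. Each homogeneous part of (\ref{eq-LMO}) is thus a finite sum of products of polynomial functions.
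\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{thm-main}
For every link $L$ in a rational homology sphere $M$, we have
$$Z(M,L)=Z(M,\emptyset)\,\ZL(M,L).$$
\end{thm}

\begin{proof}
Fix $M$, $\src$ and $n$, and let $f(L)$ be the degree $n$ part of the difference of the two sides. By Theorem \ref{thm-known} (1), $f$ is an isotopy invariant. By Propositions \ref{prop-Zpoly} and \ref{prop-LMOpoly}, it is polynomial.

If $L$ is contained in a ball, then Theorem \ref{thm-known} (2), Corollary \ref{cor-S3} and (\ref{eq-local}) give
$$Z(M,L)=Z(M,\emptyset)\,Z(S^3,L)=Z(M,\emptyset)\,Z^K(L)=Z(M,\emptyset)\,\ZL(M,L).$$
So $f$ vanishes on these links. Since $H_1(M;\Q)=0$, Theorem \ref{thm-rigid} gives $f=0$.
\end{proof}

\begin{rem}
The proof shows more generally that $\ZL(M,-)$ is the only extension of the Kontsevich integral to links in $M$ which is polynomial in each degree. It gives no information on $Z(M,\emptyset)$, since multiplying $Z(M,-)$ by a constant preserves polynomiality.
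\end{rem}

\end{document}
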